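\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\bD}{\mathbf D}
\newcommand{\bJ}{\mathbf J}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\sV}{\mathsf V}
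\newcommand{\RG}{R\Gamma}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\fib}{fib}

\begin{document}

\title[Strange duality on every projective surface]{Strange Duality for Large Second Chern Class on Every Projective Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the sections of the Donaldson line bundles on the Gieseker moduli spaces of an arbitrary smooth complex projective surface when $c_2$ is large. Let $L$ be the class of a smooth irreducible curve of positive self-intersection. In every rank $r\ge2$ and for every polarization, we prove that Le Potier's strange duality map, with values in the theta functions on the moduli of one-dimensional sheaves supported on $|L|$, is an isomorphism for $c_2\gg0$. The second moduli space is taken with its natural derived structure. This structure is trivial over reduced curves, and trivial everywhere if $-K_X$ is nef.
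\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective surface with an ample divisor $H$. Write $M_n$ for the Gieseker moduli space of $H$-semistable sheaves of rank $r\ge2$ with determinant $\xi$ and $c_2=n$. A line bundle $L$ on $X$ with $r\mid\xi\cdot L$ gives a determinant line bundle $\lambda$ on the moduli space, the algebraic form of Donaldson's class $\mu(L)$. When $L$ is a large multiple of $H$, the sections of the powers of $\lambda$ define J.~Li's morphism from the Gieseker compactification to the Uhlenbeck compactification \cite{Li}. Hu and W.-P.~Li \cite{HuLi} used this morphism to compare the Uhlenbeck compactifications of neighbouring polarizations.

The sections themselves are much less well understood than the morphism they define. Le Potier proposed to describe them by a second moduli space, that of one-dimensional sheaves $F$ supported on the curves of $|L|$, with $\chi(E\otimes F)=0$ for $E\in M_n$. The divisor $\{(E,F):H^0(E\otimes F)\ne0\}$ induces a map from the dual of $H^0(M_n,\lambda)$ to a space of theta functions on the second moduli space. His \emph{strange duality conjecture}, first made for the plane, says that this map is an isomorphism. For the question on a general surface see \cite[\S1]{MO2}.

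On a smooth curve the analogous statement is a theorem of Beauville, Narasimhan and Ramanan \cite{BNR} at level one, and of Belkale \cite{Be} and Marian and Oprea \cite{MO1} at all levels. On surfaces the known cases are special. Danila \cite{Da}, Abe \cite{Ab}, G\"ottsche and Yuan \cite{GY} and Yuan \cite{Y1} treated rational surfaces under restrictions on the numerical invariants. On the plane with $\xi=\cO$, Yuan \cite{Y2} showed that the map is bijective for $n=r$ and has maximal rank for $n\ge r$. There are also results for generic K3 and abelian surfaces \cite{MO3,BMOY}. We know of no earlier result in rank at least two that applies to surfaces of general type.

In this paper we prove the conjecture for large $c_2$ on every surface. Let $L$ be the class of a smooth irreducible curve of genus $g$ with $L^2>0$. Let $\bJ$ be the derived moduli stack of semistable one-dimensional sheaves over $|L|$, and $\Theta$ its theta bundle (Definition~\ref{d:J}). Our main result (Theorem~\ref{t:main}) is that, \emph{for every $X$, $H$, $r\ge2$ and $\xi$ with $r\mid\xi\cdot L$, the strange duality map
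\[
\mathrm{SD}_n\colon H^0(M_n,\lambda)^\vee\longrightarrow H^0\bigl(\bJ,\Theta\otimes\cO_{|L|}(n)\bigr)
\]
is an isomorphism for all sufficiently large $n$.}

The derived structure concerns only non-reduced curves. It arises because, if $k\Gamma\in|L|$ with $\Gamma$ smooth, the rank $k$ bundles on $\Gamma$ exceed the expected dimension of a fibre of $\bJ\to|L|$ by $\binom k2K_X\cdot\Gamma$. If $-K_X$ is nef, or if all curves in $|L|$ are reduced, then $\bJ$ is an ordinary stack and we get the conjecture in its classical form for $n\gg0$ (Corollary~\ref{c:classical}). This covers all ranks and degrees on the plane, as well as del Pezzo, K3, abelian, Enriques and bielliptic surfaces. We do not know whether the derived structure can be dropped in general, and our bound on $n$ is not effective.

Another consequence is that all the spaces $H^0(M_n,\lambda)$ with $n\gg0$ are computed by one coherent sheaf of rank $r^g$ on $|L|$. It does not depend on the polarization, and we give a formula for it in terms of Hilbert schemes of points on the curves (Corollary~\ref{c:formula}).

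The proof computes both sides on these Hilbert schemes. For one-dimensional sheaves we do this by varying the stability condition (\S\S3--4). The use of pairs goes back to Thaddeus \cite{Th}. We control the change in cohomology by Halpern-Leistner's derived form \cite{HL1,HL2} of the localization method of Teleman and Woodward \cite{TW}. We also use Haiman's theorems and Arinkin's construction of the Poincar\'e sheaf \cite{Ar}. On $M_n$ we show that a section is determined by its restriction to the boundary (\S5), and then study it on spaces of extensions (\S6). Bertram \cite{Ber} and Feigin and Stoyanovsky \cite{FS} have related descriptions of theta functions on smooth curves, and Danila \cite{Da} also passes from $M_n$ to Hilbert schemes of points.

\section{Background materials}

Write $K=K_X$. Replacing $H$ by a multiple, we assume that it is very ample and that its smooth members have genus at least $3$. We fix $r\ge2$, a line bundle $\xi$, and $L=\cO(C_0)$, where $C_0$ is a smooth irreducible curve of genus $g$ with $C_0^2>0$. We assume that $\chi_0=-\xi\cdot L/r$ is an integer, and put $P=|L|$. Since $L$ is nef and big, the Hodge index theorem gives
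\begin{equation}\label{e:conn}
C'\cdot C''>0\quad\text{if $L\equiv C'+C''$ with $C',C''$ effective and nonzero.}
\end{equation}

Complexes are graded cohomologically, and \emph{connective} means concentrated in degrees $\le0$. Operations on complexes are derived. For families of sheaves on $X$, expressions such as $\RG(E\otimes F)$ and $\RHom(F,F')$ denote cohomology along $X$. We write $\mu$-stable for Mumford--Takemoto $H$-stable.

\begin{thm}[{\cite{GL}, \cite{OG}, \cite[Chapter 9]{HuyL}}]\label{t:GL}
There is $n_1$ such that for $n\ge n_1$ the scheme $M_n$ is normal and irreducible of dimension $2rn-(r-1)\xi^2-(r^2-1)\chi(\cO_X)$. The sheaves that are not $\mu$-stable have codimension at least $2$, and the $\mu$-stable bundles with $H^2(\mathcal End_0E)=0$ are dense.
\end{thm}

Let $\fM_n$ be the stack of $\mu$-stable sheaves $E$ of rank $r$ with $c_2=n$ and an isomorphism $\det E\cong\xi$. Put
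\[
\lambda(E)=\det\RG(E\otimes L^{-1})\otimes\det\RG(E)^{-1},\qquad V_n=H^0(\fM_n,\lambda).
\]
As $r\mid\xi\cdot L$, the bundle $\lambda$ descends to the $\mu$-stable part of $M_n$. For $n\ge n_1$ we use the same letter for its reflexive extension, so that $V_n=H^0(M_n,\lambda)$. This extension is Le Potier's determinant line bundle whenever the latter is defined on all of $M_n$.

For a perfect complex $\cP$ of Tor-amplitude $[0,1]$, let $p$ be the projection from the derived space $\PP(\cP)$ of lines in $\cP$.

\begin{lem}\label{l:two}
Let $\cP$ and $\cM$ be perfect complexes of Tor-amplitude $[0,1]$ and $[-1,0]$ on a derived stack.
\par(i) If $\rk\cP>0$, then $Rp_*\cO_{\PP(\cP)}=\cO$.
\par(ii) In rank $d\ge0$ there are canonical maps $\det\cP\to\Lambda^d\cP$ and $\Lambda^d\cM\to\det\cM$, which are the usual isomorphisms for vector bundles. The cone of the second is $\det\cM\otimes Rp_*\cO_{\PP(\cM[-1])}$.
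\par(iii) For $d=0$ the first map is a section of $(\det\cP)^{-1}$, the \emph{canonical section}. It is multiplicative in exact triangles and is unchanged under $\cP\mapsto\cP^\vee[-1]$.
\par(iv) If $\epsilon\colon\cP\to\cM$ and both ranks are $d$, then the composite $\det\cP\to\Lambda^d\cP\to\Lambda^d\cM\to\det\cM$ is the canonical section of $\fib(\epsilon)$.
\end{lem}

\begin{proof}
Part (i) follows from the Koszul complex on a projective bundle. For the rest it suffices to treat the universal case. The stacks classifying such complexes, triangles and maps are smooth, and are locally given by generic matrices. There $\Lambda^d\cM$ is the Eagon--Northcott resolution of the ideal of maximal minors, twisted by $\det\cM$. The space $\PP(\cM[-1])$ is the standard rational resolution of the determinantal locus. This gives (ii), the first map being dual to the second. The identities in (iii) and (iv) hold on the dense open set where the given complexes are vector bundles, hence everywhere.
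\end{proof}

For a numerical class $\beta$, let $\fF(\beta,\chi)$ be the derived stack of pure one-dimensional sheaves with $c_1\equiv\beta$ and Euler characteristic $\chi$. It is quasi-smooth with tangent complex $\RHom(F,F)[1]$, and in general it is not quasi-compact. Let $\bD_\beta$ be the derived scheme of line bundles of class $\beta$ with a nonzero section, and let $\cC\subset X\times\bD_\beta$ be the universal curve. The canonical section of $F[-1]$ is a section of $\det F$. It defines the support map $\pi\colon\fF(\beta,\chi)\to\bD_\beta$, which is additive in exact sequences. For a perfect complex or a $K$-theory class $V$ put
\[
\theta_V(F)=\det\RG(V\otimes F)^{-1}.
\]

\begin{defn}\label{d:J}
Put $\delta(F)=r\chi(F)+\xi\cdot c_1(F)$. A sheaf in $\fF=\fF(L,\chi_0)$ is \emph{semistable} if $\delta\le0$ on all its subsheaves. Let $\fF^{ss}$ be the stack of semistable sheaves, and put
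\[
\bJ=\fF^{ss}\times_{\bD_L}P,\qquad\Theta=\theta_{\cO^{r-1}\oplus\xi},\qquad\Theta(n)=\Theta\otimes\pi^*\cO_P(n).
\]
\end{defn}

If $B$ is a line bundle with $\xi+rB$ ample, then $F$ is semistable exactly when $F\otimes B^{-1}$ is Gieseker semistable for $\xi+rB$. So $\fF^{ss}$ is open and quasi-compact, and the classical truncation of $\bJ$ has a projective moduli space $J$. For $\xi=\cO$ this is the usual moduli space of semistable sheaves with determinant $L$ and $\chi=0$.

\begin{lem}\label{l:K}
Let $T$ be a scheme of finite type and $V$ a perfect complex of rank $k$ on $T\times X$. \'Etale locally on $T$ there are sections $z_i$ of $T\times X\to T$ with
\[
[V]=(k-1)[\cO]+[\det V]+\textstyle\sum\pm[\cO_{z_i}]\quad\text{in }K_0(T\times X).
\]
\end{lem}

\begin{proof}
We work near a point of $T$, modulo the ideal generated by classes of sections. Let $V$ be a sufficiently positive bundle of rank $k\ge2$. Then $k-2$ general sections span a subbundle, and a general section of the quotient has zero scheme \'etale over $T$. The Koszul complex gives the claim for $V$. In particular $(1-[B])(1-[B'])\equiv0$ for sufficiently positive line bundles, hence for all line bundles. So the claim is stable under sums, differences and twists, and it follows in general.
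\end{proof}

Note that $\theta_{\cO_z}=\cO(-\cC)|_z$ comes from $\bD_\beta$.

Let $X^{[e]}\xleftarrow{\ \tau\ }\widetilde X_e\xrightarrow{\ \rho\ }X^e$ be the isospectral Hilbert scheme. Write $V^{[e]}$ for the tautological bundle of a bundle $V$. For a line bundle $B$, write $B_{(e)}$ for the line bundle with fibres $\Nm_Z(B)$.

\begin{thm}[{\cite{Ha1,Ha2,BKR}; see \cite{Sc,Kr} for general $X$}]\label{t:haiman}
The map $\tau$ is finite and flat. Multiplication followed by projection to $(\tau_*\cO)^{\sgn}=\det\cO^{[e]}$ is a perfect pairing on $\tau_*\cO$; in particular $\omega_\tau$ is a line bundle. One has $R\rho_*\cO=\cO$. The functor $\Psi=(\tau_*\rho^*(-))^{\sgn}$ is an equivalence from the $\fS_e$-equivariant derived category of $X^e$ to the derived category of $X^{[e]}$.
\end{thm}

The inverse of $\Psi$ is its adjoint $R\rho_*(\omega_\tau\otimes\tau^*(-))\otimes\sgn$. By duality, $R^q\rho_*\omega_\tau=0$ for $q>0$. Following \cite{Ar}, put $\cQ_e(V)=\Psi(V^{\boxtimes e})$. For a line bundle $B$,
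\begin{equation}\label{e:Q}
\cQ_e(B)=\det B^{[e]},\quad\cQ_e(V\otimes B)=\cQ_e(V)\otimes B_{(e)},\quad\RG(X^{[e]},\cQ_e(V))=\Lambda^e\RG(V).
\end{equation}
The sheaf $\tau_*\cO$ is a quotient of $(\cO^{[e]})^{\otimes e}$. Over the curvilinear locus the relations are $w^{\otimes e}=\Nm(w)$ for $w\in\cO^{[e]}$ \cite[\S3.2]{Ar}.

\begin{lem}\label{l:hilb}
Let $C\subset X$ be any nonzero effective divisor. The subschemes of length $e$ supported on $C$ form a set of dimension $e$. Those which are not curvilinear, or which meet a given finite set, have dimension $\le e-1$. Those which are not Gorenstein have dimension $\le e-2$.
\end{lem}

\begin{proof}
The punctual Hilbert scheme of length $k$ and the punctual nested scheme of lengths $(k-1,k)$ are irreducible of dimension $k-1$, and their general members are curvilinear (see \cite{BE}). The second has fibres of positive dimension over the non-Gorenstein locus of the first. So that locus has dimension $\le k-3$. Now stratify by the lengths at the points of the support.
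\end{proof}

The relative Hilbert scheme $\cC^{[e]}$ of a family of curves over $T$ is the zero scheme of a section of a bundle of rank $e$ on $X^{[e]}\times T$. By the lemma it is flat over $T$, and its fibres are local complete intersections of dimension $e$. We put $\widetilde\cC_e=\tau^{-1}(\cC^{[e]})$.

\section{Strata and weights}

We compare the cohomology of $\fF(\beta,\chi)$ with that of two quasi-compact stacks. Let $\fY$ be one of the following.

(A) $\fY=\fF$. For $F\in\fY$ let $F'\subset F$ be the smallest subsheaf on which $\delta$ attains its maximum. Put $I=F'[-1]$. The open set $\fY^\circ$ where $F'=0$ is $\fF^{ss}$.

(B) $\fY=\fP_V$ is the derived stack of pairs $(F,s)$, where $F\in\fF(\beta,\chi)$, $V$ is a fixed vector bundle and $s\colon V\to F$ is nonzero. Let $F'$ be the saturation of the image of $s$. Put $I=\fib(V\to F')$. Let $\fY^\circ$ be the open set where $F'=F$.

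In both cases $F''=F/F'$ is pure, and we write $C',C''$ for the supports of $F',F''$. Outside $\fY^\circ$, fixing the numerical class of $F'$ defines a \emph{stratum} $\cS$, a derived stack of extensions of $F''$ by $F'$. Its \emph{centre} $\cZ$ parametrizes $F'$ (with $s$ in case (B)) and $F''$. Both are quasi-smooth. Put
\[
N=\RHom(I,F''),\qquad N^+=\RHom(F',F''\otimes K)[1].
\]
Then $N$ is the normal complex of $\cS\to\fY$. By Serre duality, $\cS\to\cZ$ is the total space of the dual of $N^+$. We measure \emph{weights} by letting $\mathbb G_m$ scale $F''$. Thus $N$ and $N^+$ have weight $1$.

Order the strata lexicographically by $(\delta(F'),-H\cdot C')$ in case (A), and by $(H\cdot C'',-\chi(F''))$ in case (B). Finitely many strata have a given label. In case (B) the image of $s$ is a quotient of $V|_{C'}$, so $\chi(F')$ is bounded below. Hence in both cases the labels are well ordered, of type at most a finite multiple of $\omega$.

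\begin{lem}
The union $\fY_{\le t}$ of $\fY^\circ$ and the strata with label $\le t$ is open. The strata with label $t$ are closed substacks of it.
\end{lem}

\begin{proof}
Consider the relative Quot scheme of quotients $F\to F''$ with label $t$, killing $s$ in case (B). It is proper over $\fY$. If such a quotient exists, then the canonical quotient has label $\ge t$, with equality only if the two agree. This gives openness. Over $\fY_{\le t}$ the Quot scheme is the classical truncation of the union of the strata with label $t$. It is injective on points, and unramified because $H^{-1}(N)=0$. So it is a closed immersion.
\end{proof}

The next result is deduced in the sources quoted from the deformation to the normal cone of Gaitsgory and Rozenblyum \cite{GR}.

\begin{thm}[{\cite[\S5]{HL1}, \cite{HL2}}]\label{t:HL}
Let $\iota\colon\cS\to\mathcal Y$ be a closed immersion of quasi-smooth derived stacks with normal complex $N$. The local cohomology complex of $\cO_{\mathcal Y}$ along $\cS$ has an exhaustive increasing filtration with graded pieces $\iota_*(\nu\otimes\Sym^iN)[-\rk N]$, $i\ge0$. Here $\nu[-\rk N]$ is the relative dualizing complex, and $\nu\cong\det N$.
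\end{thm}

We use the last isomorphism only on classical truncations.

\begin{defn}\label{d:taut}
Let $S$ be a quasi-smooth affine derived scheme. A complex on $S\times\fF(\beta,\chi)$ is \emph{tautological of level $l$} if it has the form
\[
\cG=\cL\otimes\RG(U_1\otimes F)\otimes\dots\otimes\RG(U_e\otimes F)
\]
and the scalar automorphisms of $F$ act trivially on it. Here the $U_i$ are perfect complexes on $S\times X$, and $\cL$ is a line bundle. For each closed point $y\in S$, we require that $\cL\cong\theta_{\alpha_y}$ on the classical truncation of $\{y\}\times\fF(\beta,\chi)$, where $\alpha_y\in K(X)$ has rank $l$ and a fixed numerical first Chern class $c_1(\alpha)$.
\end{defn}

From now on a subscript $U$ denotes the preimage of an affine open set $U\subset S\times\bD_\beta$.

\begin{prop}\label{p:local}
Let $\cG$ be tautological, and let $\cS$ be a stratum. The cohomology of $\cG$ with supports in $(S\times\cS)_U$ has a finite filtration with graded pieces
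\[
\RG\bigl((S\times\cZ)_U,\ \cG^k\otimes\nu\otimes\Sym^iN\otimes\Sym^jN^+\bigr)[-\rk N],\qquad k+\rk N+i+j=0,
\]
where $\cG^k$ is the weight $k$ part of $\cG$ on the centre.
\end{prop}

\begin{proof}
The direct image of $\cO_\cS$ on $\cZ$ is $\Sym N^+$. A line bundle on a stratum is pulled back from the centre \cite[\S2]{HL1}, and $F$ is an extension of $F''$ by $F'$. So $\cG$ restricted to $S\times\cS$ is a finite extension of the pull-backs of the $\cG^k$. Apply Theorem~\ref{t:HL} over a quasi-compact open subset of the centre, where cohomology commutes with filtered colimits. Only terms of weight zero contribute. They form a finite set that does not depend on the open subset. Now pass to the limit over these subsets.
\end{proof}

\begin{prop}\label{p:ss}
Let $\cL=\cO$, or $\cL=\theta_E$ with $E$ of rank $r$ and determinant $\xi$. Then $\RG(\fF_U,\cL)=\RG(\fF^{ss}_U,\cL)$.
\end{prop}

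\begin{proof}
In case (A) we have $\rk N=C'\cdot C''>0$ by \eqref{e:conn}. The weight of $\cL$ is $0$ or $-\delta(F'')=\delta(F')>0$. So no stratum contributes.
\end{proof}

The classical form of the next lemma is in \cite[Appendix B]{PT}. For $Z\subset C$ write $\cO_C(Z)=\mathcal Hom(I_{Z/C},\cO_C)$.

\begin{lem}\label{l:PT}
Let $B$ be a line bundle. Over $\bD_\beta$, the stack $\fP^\circ_{B^{-1}}$ is a relative Hilbert scheme $\cC^{[m]}$, with $F=\cO_C(Z)\otimes B^{-1}$.
\end{lem}

\begin{proof}
For a pair in $\fP^\circ_{B^{-1}}$ we have a triangle $B\to I^\vee\to F^\vee[1]$. So $I^\vee$ is a sheaf of projective dimension $\le1$. It is invertible outside a finite set, hence torsion-free of rank one. Conversely, a nonzero map from $B$ to such a sheaf has pure cokernel and dualizes to a pair. Both operations work in derived families.

The derived stack of torsion-free sheaves of rank one is the product of the Hilbert scheme of points and the derived Picard stack, because the traceless $\Ext^2$ vanishes. Thus a pair is the same as a subscheme $Z$ together with a line bundle and a nonzero section vanishing on $Z$. By Lemma~\ref{l:two}(iii),(iv), this section is the canonical section of $\det F$. Dualizing $I^\vee/B$ gives the formula for $F$.
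\end{proof}

\begin{prop}\label{p:pairs}
Let $\cG$ be tautological of level one. If $B$ is sufficiently ample, then
\[
\RG((S\times\fF(\beta,\chi))_U,\cG)=\RG((S\times\fP^\circ_{B^{-1}})_U,\cG).
\]
In particular $R\pi_*\cG$ is a perfect complex on $S\times\bD_\beta$, and its pull-backs can be computed on relative Hilbert schemes.
\end{prop}

\begin{proof}
The stack $\fP_V$ is a $\mathbb G_m$-torsor over $\PP(\RHom(V,F))$, and the scalar automorphisms of $F$ act simply transitively on its fibres. So $\cG$ has the same cohomology on both. Since $\chi(B\otimes F)>0$, Lemma~\ref{l:two}(i) lets us replace $\fF(\beta,\chi)$ by $\fP_{B^{-1}}$. On a stratum we have $\rk N=\chi(B\otimes F'')+C'\cdot C''$, and the weights $k$ of $\cG$ are at least $-\chi(\alpha_y\otimes F'')$. Hence
\[
k+\rk N\ge(B-c_1(\alpha))\cdot C''+C'\cdot C''.
\]
There are finitely many numerical classes $C''$, so this is positive for $B$ sufficiently ample. Then no stratum contributes.
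\end{proof}

\section{Theta functions on the moduli of one-dimensional sheaves}

We begin with level one. The following symmetry extends that of Arinkin's Poincar\'e sheaf to arbitrary curves on $X$.

\begin{lem}\label{l:sym}
Let $\cC\subset X\times T$ be a family of curves over a scheme of finite type, and let $Z,Z'$ be the universal subschemes of lengths $m,e$. Then
\[
\cQ_e(\cO_\cC(Z))\otimes(\det\cO^{[e]})^{-1}\quad\text{and}\quad\cQ_m(\cO_\cC(Z'))\otimes(\det\cO^{[m]})^{-1}
\]
are isomorphic sheaves on $\cC^{[m]}\times_T\cC^{[e]}$.
\end{lem}

\begin{proof}
The first is a complex of Tor-amplitude $[-e,0]$ on $\cC^{[m]}\times X^{[e]}$. On each fibre $X^{[e]}$ its support has codimension at least $e$, by Lemma~\ref{l:hilb}. By the acyclicity lemma it is a sheaf, flat over $\cC^{[m]}$, with Cohen--Macaulay fibres of dimension $e$. By Lemma~\ref{l:hilb} again, it has no sections supported where $Z\cap Z'\ne\emptyset$.

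Let $\Omega$ be the open set where $Z\cap Z'=\emptyset$. On $\Omega$ we may replace $\cO_\cC(Z)$ by $\cO_\cC$, and
\[
\cQ_e(\cO_\cC)=\Lambda^e(\cO_{Z'\cap\cC})=\det\cO^{[e]}|_{\cC^{[e]}}.
\]
So the first sheaf is supported on the scheme $\cC^{[m]}\times_T\cC^{[e]}$. It is a subsheaf of the direct image from $\Omega$ of the structure sheaf of that scheme. The same holds for the second sheaf. We claim that the two subsheaves are equal.

Suppose first that $T$ is a sufficiently ample complete linear system. Both sheaves are then Cohen--Macaulay. Outside codimension two, $Z$ and $Z'$ lie in the smooth locus of the curve. There both sheaves are the line bundle of the resultant divisor. So they are equal.

In general the claim is local, and it depends only on $\cC$ near $Z\cup Z'$. Locally on $T$ we can add to $\cC$ a family of curves missing $Z\cup Z'$, so that the sum lies in a fixed sufficiently ample linear system. The claim follows by base change.
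\end{proof}

On $\fF(\beta,e)$ put $\cG_e=R\pi_*(\theta_\cO\otimes F^{\boxtimes e})$. Apply Proposition~\ref{p:pairs} with $S$ open in $X^e$ and the $U_i$ the structure sheaves of the diagonals. It shows that $\cG_e$ is an $\fS_e$-equivariant perfect complex on $X^e\times\bD_\beta$.

\begin{prop}\label{p:one}
For a scheme $T$ of finite type over $\bD_\beta$ we have $\Psi(\cG_e|_T)\cong\cO_{\cC^{[e]}}$. Equivalently, $\cG_e|_T\cong R\rho_*(\omega_\tau|_{\widetilde\cC_e})\otimes\sgn$.
\end{prop}

\begin{proof}
We must push $\theta_\cO(F)\otimes\cQ_e(F)$ forward along $\cC^{[m]}\to T$, where $F=\cO_\cC(Z)\otimes B^{-1}$ and $B$ is sufficiently ample. Put $\omega=K(\cC)$. The sequence
\begin{equation}\label{e:OZ}
0\to\cO_\cC\to\cO_\cC(Z)\to\omega_Z\otimes\omega^{-1}\to0
\end{equation}
gives $\theta_\cO(F)=\det\RG(B^{-1}|_\cC)^{-1}\otimes\det(\omega B)^{[m]}$. By Lemma~\ref{l:sym} and \eqref{e:Q},
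\[
\theta_\cO(F)\otimes\cQ_e(F)\cong\det\RG(B^{-1}|_\cC)^{-1}\otimes\det(B^{-1})^{[e]}\otimes\cQ_m(\cO_\cC(Z')\otimes\omega B).
\]
The last factor pushes forward to $\Lambda^m\RG(\cO_\cC(Z')\otimes\omega B)$ on $\cC^{[e]}$. The complex $\RG(\cO_\cC(Z')\otimes\omega B)$ is a vector bundle, because $B$ is sufficiently ample. Its rank is $e-\chi(B^{-1}|_C)=m$, because $\chi(F)=e$. By \eqref{e:OZ} for $Z'$ and Serre duality, its determinant cancels the first two factors.
\end{proof}

\begin{cor}\label{c:bound}
Let $\cG$ be tautological of level one, with $U_1,\dots,U_e$ connective. Then $R\pi_*\cG$ lies in degrees $\le e$.
\end{cor}

\begin{proof}
The complex is perfect, so we may check this at a closed point $(y,C)$. Its fibre is computed on the scheme $C^{[m]}$, where $\cL\cong\theta_{\det\alpha_y}$ by Lemma~\ref{l:K}. Twisting $F$, we may assume $\det\alpha_y=\cO$. By Proposition~\ref{p:one}, the fibre is the cohomology of the connective complex $\omega_\tau\otimes\rho^*(\boxtimes_iU_{i,y})$ on $\widetilde C_e$, which has dimension $e$.
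\end{proof}

The stack $\fF^{ss}$ is quasi-compact with affine stabilizers. So direct images from it commute with base change.

\begin{cor}\label{c:O}
For $\pi\colon\bJ\to P$ we have $\pi_*\cO=\cO_P$, and $R^q\pi_*\cO=0$ for $q<0$.
\end{cor}

\begin{proof}
Choose $B$ with $H^1(B\otimes F)=0$ for all semistable $F$, and put $e=\chi(B\otimes F)$. The canonical map $\cO\to\theta_B\otimes\Lambda^e\RG(B\otimes F)$ on $\fF$ is an isomorphism on $\fF^{ss}$. By Proposition~\ref{p:ss}, $R\pi_*\cO_{\fF^{ss}}$ is therefore a retract of $R\pi_*(\theta_B\otimes\Lambda^e\RG(B\otimes F))$. By Proposition~\ref{p:one}, the latter pulls back to $Rh_*\cO$ on $P$, where $h\colon\cC^{[e]}\to P$. The map $h$ is flat and proper, with smooth connected general fibre, so $h_*\cO=\cO_P$. Since $\bJ$ is nonempty, the result follows.
\end{proof}

We now pass from level one to level $r$. For a large integer $a$ put
\begin{equation}\label{e:AG}
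G=\cO(-aH)^{r-1},\quad A=\xi((r-1)aH),\quad W=G^\vee\otimes A\otimes K,\quad d=(r-1)(aH\cdot L-\chi_0).
\end{equation}
On $\fF$ the complexes $\RG(A\otimes F)$ and $\cM=\RG(G\otimes F)[1]$ have rank $d$. Lemma~\ref{l:two} gives a map
\begin{equation}\label{e:compare}
\theta_A\otimes\Lambda^d\cM\longrightarrow\theta_A\otimes\det\cM=\theta_{A\oplus G}.
\end{equation}
Its source is a summand of a tautological complex of level one. On $\bJ$ its target is $\Theta(c_2(A\oplus G))$, by Lemma~\ref{l:K}. Weights do not force the cone to be acyclic, but we shall see that its cohomology lies in very negative degrees.

\begin{lem}\label{l:dim}
The dimension of the classical truncation of $\fF(\beta,\chi)$ has a finite upper bound depending only on $\beta$.
\end{lem}

\begin{proof}
Stratify by the type of the Harder--Narasimhan filtration for $H$, with factors $F_1,F_2,\dots$ of decreasing slope. Up to twists by $H$, finitely many stacks of semistable sheaves occur. Extending $F_j$ by the preceding step $F_{<j}$ of the filtration adds
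\[
(\mathrm{ext}^1-\hom)(F_j,F_{<j})\le c_1(F_j)\cdot c_1(F_{<j})+\textstyle\sum_{i<j}\hom(F_i,F_j\otimes K)
\]
to the dimension. Choose $k$ with $kH-K$ globally generated, so that $F_j\otimes K\subset F_j(kH)$. A term of the sum vanishes unless the two slopes differ by at most $k$. Such pairs are bounded up to a common twist.
\end{proof}

\begin{prop}\label{p:cone}
There is a constant $c$ such that, for $a\gg0$ and every affine open $U\subset\bD_L$, the cohomology on $\fF_U$ of the cone of \eqref{e:compare} lies in degrees $\le c-ra$.
\end{prop}

\begin{proof}
By Lemma~\ref{l:two}(ii) this cohomology is $\RG((\fP_{G^\vee})_U,\theta_{A\oplus G})$. We use the stratification (B). Constants below are independent of $a$ and of the stratum.

The sheaf $F'(-aH)$ contains a quotient of $\cO_{C'}^{r-1}$ with finite colength. So $h^1(F'(-aH))$ is bounded, and
\begin{equation}\label{e:est}
\hom(G^\vee,F')\le\chi(G\otimes F')+\mathrm{const},\qquad\chi(A\otimes F')\ge ra-\mathrm{const}.
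\end{equation}
Also $F'\ne F$ for $a\gg0$, because $\chi(F(-aH))=\chi_0-aH\cdot L$. So $\fP^\circ_{G^\vee}$ is empty.

The centre of a stratum is $S'\times\fF''$. Here $\fF''$ is the stack of \emph{all} pure sheaves in the class of $F''$, and $S'$ parametrizes the generically surjective pairs $G^\vee\to F'$. These pairs have no automorphisms. They are bounded, since the slopes of the pure quotients of $F'$ are bounded below. So $S'$ is a quasi-smooth derived algebraic space of finite type. By Lemma~\ref{l:dim} and \eqref{e:est}, its classical truncation has dimension at most $\chi(G\otimes F')+\mathrm{const}$.

Consider a piece in Proposition~\ref{p:local}. The weight of $\theta_{A\oplus G}$ is $\delta(F')$, so
\[
\rk N+i+j=-\delta(F')=-\chi(A\otimes F')-\chi(G\otimes F').
\]
Over a point of $S'$, the line bundle $\theta_{A\oplus G}\otimes\nu$ is $\theta_\alpha(F'')$ with $\alpha=[A]+[G]-[I^\vee]$. This class has rank one. Moreover
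\[
N=\RG(I^\vee\otimes F''),\qquad N^+=\RG(F'^\vee[1]\otimes K\otimes F''),
\]
and $I^\vee$ and $F'^\vee[1]$ are connective. Symmetric powers are summands of tensor powers. So Corollary~\ref{c:bound} applies over affine \'etale charts of $S'$. It shows that the direct image on $S'\times\bD_{C''}$ lies in degrees $\le i+j$. Cohomology on an open subset of $S'\times\bD_{C''}$ raises degrees by at most the dimension. Hence the piece lies in degrees at most
\[
\rk N+i+j+\chi(G\otimes F')+\mathrm{const}=-\chi(A\otimes F')+\mathrm{const}\le\mathrm{const}-ra.
\]

Now add the strata in order. The bound is preserved at each step, and rises by at most one at a limit, where $\varprojlim^1$ appears. There are at most $H\cdot L$ limits.
\end{proof}

\begin{thm}\label{t:W}
The sheaves $R^q\pi_*\Theta$ on $P$ are coherent and vanish for $q>0$. Put $\cW=\pi_*\Theta$. For $a\gg0$ and $h\colon\cC^{[d]}\to P$,
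\begin{equation}\label{e:W}
\cW(c_2(A\oplus G))\cong R^dh_*\,\cQ_d(G^\vee\otimes A)^\vee.
\end{equation}
If $R$ is an Artinian quotient of the local ring of $P$ at a closed point, then there is an isomorphism, natural in the finite $R$-module $\sV$,
\begin{equation}\label{e:dual}
\Hom_R(\cW\otimes R,\sV)\cong H^0\bigl(\cC_R^{[d]},\ \cQ_d(W)\otimes\det L^{[d]}\otimes_R\sV\bigr).
\end{equation}
\end{thm}

\begin{proof}
We have $\Lambda^d\cM=\Sym^d(\RG(G\otimes F))[d]$. Apply Proposition~\ref{p:one} to the sheaves $A\otimes F$. On $P$, the direct image of $\theta_A\otimes\Lambda^d\cM$ is
\[
\RHom_{\fS_d}\bigl((G^\vee\otimes A)^{\boxtimes d},\cG_d\bigr)[d]=Rh_*\,\cQ_d(G^\vee\otimes A)^\vee[d],
\]
because $\Psi$ is an equivalence. This is a connective perfect complex. By Propositions~\ref{p:ss} and~\ref{p:cone}, it maps to $R\pi_*\Theta(c_2(A\oplus G))$ with cone in degrees $\le c-ra$. Letting $a$ grow gives the first statement and \eqref{e:W}. Top direct images commute with base change, and the relative dualizing sheaf of $\cC_R^{[d]}$ is $K_{(d)}\otimes\det L^{[d]}$. So \eqref{e:dual} is Serre duality.
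\end{proof}

Let $C\in P$, and let $Z$ be a finite set disjoint from $C$. Over a neighbourhood of $C$, a class $\epsilon\in H^1(X\setminus Z,G\otimes A^{-1})$ gives a map $\RG(A\otimes F)\to\cM$. Let $\vartheta_\epsilon$ be the canonical section of its fibre. After trivializing $\cO_P(1)$ near $C$, we regard it as a local section of $\cW$.

\begin{prop}\label{p:span}
For $a\gg0$ there is a surjective symmetric linear map from $H^1(C,G\otimes A^{-1})^{\otimes d}$ to the fibre $\cW(C)$ which sends $(\epsilon|_C)^{\otimes d}$ to $\vartheta_\epsilon(C)$.
\end{prop}

\begin{proof}
The canonical map $\det\RG(A\otimes F)\to\Lambda^d\RG(A\otimes F)$ gives an anti-invariant global section $\kappa$ of $\cG_d$. Over $C$, the complex $\cG_d$ is the direct image of a sheaf on $\widetilde C_d$, which maps to $C^d$. So $\kappa$ gives a map $\cO_{C^d}\to\cG_d|_C$. Put $\mathcal B=(G\otimes A^{-1})^{\boxtimes d}$ and consider
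\[
H^1(C,G\otimes A^{-1})^{\otimes d}=H^d(C^d,\mathcal B)\xrightarrow{\ \kappa\ }H^d(X^d,\cG_d|_C\otimes\mathcal B)\longrightarrow\cW(C).
\]
The last map comes from $\cM^{\otimes d}\to\Lambda^d\cM$ and is surjective. The composite is symmetric, and it has the stated values by Lemma~\ref{l:two}(iv). It remains to show that the first map is surjective.

The fibre of $\rho$ over a point with $k$ distinct coordinates has dimension $d-k$. So for $q>0$ the sheaf $R^q\rho_*(\omega_\tau|_{\widetilde C_d})$ vanishes where $k>d-q$. Where $k=d-q$ it is a top direct image, hence a quotient of $R^q\rho_*\omega_\tau=0$. Its support therefore has dimension $<d-q$. By the Leray spectral sequence, it suffices to show that $\kappa$ generates $\rho_*(\omega_\tau|_{\widetilde C_d})$ on a dense open subset of $C^d$.

Let $x_1,\dots,x_d$ be distinct smooth points of $C_{\mathrm{red}}$. Near $(x_1,\dots,x_d)$ this sheaf is a line bundle on $C^d$. On the normalization of each component of $C$ take a line bundle without cohomology. Let $F_0$ be the sum of their direct images, each repeated with the multiplicity of its component. Twisting one summand at each $x_i$ gives a sheaf $A\otimes F$ with support $C$ such that $(A\otimes F)/F_0=\bigoplus\C_{x_i}$. Then $\RG(A\otimes F)$ maps isomorphically to $\bigoplus\C_{x_i}$. So the value of $\kappa$ at $F$ does not vanish at $(x_1,\dots,x_d)$, and $\kappa$ is a generator there.
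\end{proof}

\section{Canonical maps among the spaces $V_n$}

Let $n\ge n_1$. Let $Y$ be the stack of triples $(E,x,\ell)$, where $E\in\fM_n$ is locally free at $x$ and $\ell$ is a one-dimensional quotient of $E(x)$. It is a projective bundle over an open subset of $\fM_n\times X$ whose complement has codimension at least $2$. The kernel $E'$ of $\ell$ lies in $\fM_{n+1}$, and $\lambda(E')=\lambda(E)\otimes L_x$. So pulling back to $Y$ defines
\begin{equation}\label{e:partial}
\partial\colon V_{n+1}\to V_n\otimes H^0(L),\qquad s(E')=(\partial s)(E,x).
\end{equation}
This formula also holds when $E$ is not locally free at $x$. Indeed, $s(E')$ is constant on the projective space of quotients of $E(x)$, and one of these quotients is a limit of points of $Y$.

Modifications at distinct points commute. So the transposes of the maps $\partial$ make $\bigoplus_nV_n^\vee$ a graded module over the homogeneous coordinate ring $\C[P]=\Sym H^0(L)^\vee$.

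For $E$ torsion-free and $F$ pure of dimension one, the derived product $E\otimes F$ is a sheaf of dimension one. So on $\fM_n\times\bJ$ the complex $\RG(E\otimes F)$ has Tor-amplitude $[0,1]$ and rank $0$. Let $\vartheta(E,F)$ be its canonical section.

\begin{prop}\label{p:SD}
On $\fM_n\times\bJ$ we have $\theta_E(F)\cong\lambda\boxtimes\Theta(n)$. Hence $\vartheta$ defines a map $\mathrm{SD}_n\colon V_n^\vee\to H^0(\bJ,\Theta(n))$, unique up to a scalar, which sends evaluation at $E$ to $\vartheta(E,-)$. The scalars can be chosen so that $\bigoplus\mathrm{SD}_n$ is $\C[P]$-linear.
\end{prop}

\begin{proof}
By Lemma~\ref{l:K}, the bundle $\theta_E(F)\otimes\Theta(n)^{-1}$ is trivial locally on $\fM_n$. By Corollary~\ref{c:O}, the connective truncation of its direct image on $\fM_n$ is a line bundle, of which it is the pull-back. To identify this line bundle, take for $F$ a line bundle on $C_0$. Its class differs from $[\cO]-[L^{-1}]$ by classes of points, and these do not contribute because $\det E$ is fixed. So we get $\lambda$.

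On $Y\times\bJ$, Lemma~\ref{l:two}(iii) gives $\vartheta(E',F)=\vartheta(E,F)\,\sigma(x)$, where $\sigma$ is the equation of $\cC$. The identification of line bundles used here differs from the one just chosen by a unit on $Y\times\bJ$. Such a unit is constant, by Corollary~\ref{c:O} and Theorem~\ref{t:GL}. We absorb it into $\mathrm{SD}_{n+1}$.
\end{proof}

\begin{prop}\label{p:fg}
There is $n_0\ge n_1$ such that \eqref{e:partial} is injective for all $n\ge n_0$. Hence the $\C[P]$-module $\bigoplus_{n\ge n_0}V_n^\vee$ is generated by $V_{n_0}^\vee$.
\end{prop}

\begin{proof}
Suppose that $s\ne0$ and $\partial s=0$. We bound $n$ in three steps.

\emph{Step 1.} Let $Y^0\subset Y$ be the part where $E$ is a bundle with $H^2(\mathcal End_0E)=0$. For such $E$, the stack $\fM_{n+1}$ is smooth at $E'$, and its tangent space maps onto $H^0(\mathcal Ext^1(E',E'))$. Near $x$ we have $E'\cong\cO^{r-1}\oplus\mathfrak m_x$. Let $\ell$ also denote the quotient line. The image of
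\[
\mathcal Ext^1(E',E')\to\mathcal Ext^1(E',E)=\Hom(\ell,E(x))\otimes K_x^{-1}
\]
is $\Hom(\ell,\ker\ell)\otimes K_x^{-1}$, which has dimension $r-1$. Tangent vectors to $Y^0$ map to zero in it. The map $Y^0\to\fM_{n+1}$ is unramified, because a deformation of $E$ is determined by its restriction to $X\setminus x$ and $\Hom(E',E)=\C$. Its codimension is $2r-(r+1)=r-1$. So its conormal bundle is $T_{\PP(E)/X}\otimes K$.

Let $m\ge1$ be the order of vanishing of $s$ along $Y^0$. The leading term of $s$ gives sections
\[
\phi_E\in H^0(X,L\otimes K^m\otimes\Pi_m(E)),
\]
which depend algebraically on $E$ and are nonzero for general $E$. Here $\Pi_m(E)$ is the direct image of $\Sym^mT_{\PP(E)/X}$. It is the bundle of forms of degree $m$ on the cone of nilpotent endomorphisms of rank $\le1$.

\emph{Step 2.} Fix a bundle $E_0\in\fM_{n_1}$ with $H^2(\mathcal End_0E_0)=0$. Let $\Phi$ be the variety of triples $(x,v,\ell)$, where $v$ is a line in $E_0(x)$ killed by the quotient $\ell$. Sections of $L\otimes K^m\otimes\Pi_m(E_0)$ are sections of $L+m\eta$ on $\Phi$, for a fixed line bundle $\eta$. Choose any $n-n_1$ points $(x_i,v_i,\ell_i)$ of $\Phi$ with distinct $x_i$. We claim that some member of $|L+m\eta|$ has multiplicity $\ge m/2$ at all of them.

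Let $E_1\subset E_0$ be the kernel of the $\ell_i$. As in Step 1, $\fM_n$ is smooth at $E_1$, and the local first-order deformations at the $x_i$ can be prescribed. Take a general curve through $E_1$, with parameter $t$, whose normal direction at $x_i$ is $v_i$. Let $y,z$ be coordinates at $x_i$. The sheaf $E_1$ has $r+1$ generators and one relation there. So near $(x_i,0)$ the family is
\[
\cO^{r-2}\oplus\mathcal R,\qquad\mathcal R=\langle b_1,b_2,b_3\rangle/(yb_1+zb_2+tb_3).
\]
At $t=0$ the double dual of $\mathcal R$ has a basis $v,w$ with
\[
b_1=zw,\qquad b_2=-yw,\qquad b_3=v.
\]
Here $v(x_i)$ spans $v_i$, and $\ell_i$ is the coefficient of $w$.

Multiplying $\phi_{E_t}$ by a power of $t$ gives a nonzero limit $\phi_0$ away from the $x_i$. It extends to a section of $L\otimes K^m\otimes\Pi_m(E_0)$. On a punctured neighbourhood of $(x_i,0)$, the bundle $\Pi_m$ is a sum of bundles $\Sym^j\mathcal R$. The sheaves $\Sym^j\mathcal R$ have projective dimension $\le1$ on a threefold, hence depth $\ge2$. So their sections on the punctured neighbourhood are polynomials in $b_1,b_2,b_3$. Give $w$ weight $1$ and $v$ weight $-1$. It follows that the weight $p$ component of $\phi_0$ vanishes at $x_i$ to order at least $p$.

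Among the weight coordinates on $\mathfrak{sl}_r$, only the one of weight $2$ is nonzero at the endomorphism $v\otimes\ell_i$. The others have weight $\ge-2$. So a form of degree $m$ and weight $p$ vanishes there to order at least $(2m-p)/4$. The multiplicity of $\phi_0$ at $(x_i,v_i,\ell_i)$ is thus at least
\[
\min_p\bigl(\max(p,0)+(2m-p)/4\bigr)=m/2,
\]
as claimed.

\emph{Step 3.} Put $k=\dim\Phi$. Choose a very ample divisor $D$ on $\Phi$ with $D-\eta$ and $D-L$ effective, and let $n_0=n_1+5^kD^k$. Suppose that $n\ge n_0$. By Step 2 and semicontinuity, for any $5^kD^k$ distinct points there is a member of $|2mD|$ with multiplicity $\ge m/2$ at each of them. Take the base points of a general subspace of $H^0(5D)$ of dimension $k$. A general hyperplane in this subspace cuts out an irreducible curve through these points, and such curves fill a dense subset of $\Phi$. Intersecting with one that is not contained in the divisor gives
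\[
2m\cdot5^{k-1}D^k\ge\tfrac m2\cdot5^kD^k,
\]
which is false.
\end{proof}

Let $\cV$ be the coherent sheaf on $P$ associated with $\bigoplus_{n\ge n_0}V_n^\vee$. Proposition~\ref{p:SD} gives a map $\mathrm{SD}\colon\cV\to\cW$.

\section{From Gieseker's compactification to Hilbert schemes}

We keep the notation \eqref{e:AG} and study $V_n$ on the extensions
\[
0\to G\to E\to A\otimes I_Z\to0.
\]
Take $a$ so large that Theorem~\ref{t:W} and Proposition~\ref{p:span} apply, $H^1(W)=\Hom(A,G)=0$, and $E(aH)$ is globally generated for general $E\in\fM_{n_0}$. By Serre duality the extensions are classified by
\[
\Ext(Z)=\{\epsilon\in H^0(W|_Z)^\vee:\ \epsilon\text{ kills }H^0(W)\}.
\]

\begin{lem}\label{l:stable}
Let $a\gg0$. If $H^0(W(H)\otimes I_Z)=0$, then the extensions that are not $\mu$-stable have codimension at least $2$ in $\Ext(Z)$.
\end{lem}

\begin{proof}
Let $\Gamma\in|H|$ be a smooth curve missing $Z$, and let $\gamma\ge3$ be its genus. The restriction $\Ext(Z)\to\Ext^1_\Gamma(A,G)$ is surjective, since its transpose $H^0(W(H)|_\Gamma)\to H^1(W\otimes I_Z)$ is injective. A sheaf with stable restriction is $\mu$-stable. So we may work on $\Gamma$.

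Let $\mathfrak B$ be the stack of bundles of rank $r$ and determinant $\xi$ on $\Gamma$. The fibre of $\Ext^1(A,G)\to\mathfrak B$ over $E$ is open in $\Hom(G,E)$, and $\mathrm{ext}^1(A,G)=\dim\mathfrak B+\chi(G,E)$. So taking preimages lowers codimension by at most $\mathrm{ext}^1(G,E)$. For an extension $E$, this number is at most $\mathrm{ext}^1(G,G)=(r-1)^2\gamma$. It is zero unless $E$ has a quotient of slope $\le2\gamma-2-aH^2$. By the formula for the codimension of Harder--Narasimhan strata, the codimension of such bundles tends to infinity with $a$, uniformly in $\Gamma$. Finally, the non-stable bundles have codimension at least $(r-1)(\gamma-1)\ge2$ in $\mathfrak B$.
\end{proof}

Fix such an $a$ and a curve $C\in P$. Choose a finite set $Z_0$ disjoint from $C$ with
\[
H^0(W(H)\otimes I_{Z_0})=H^0(W(C)\otimes I_{Z_0})=0,\qquad c_2(A\oplus G)+|Z_0|\ge n_0.
\]

\begin{prop}\label{p:onto}
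The map $\mathrm{SD}\colon\cV\to\cW$ is surjective.
\end{prop}

\begin{proof}
A general $\epsilon\in\Ext(Z_0)$ gives a $\mu$-stable sheaf $E$. Near $C$, the section $\vartheta(E,-)$ equals $\vartheta_\epsilon$ up to a unit, and this unit comes from $P$ by Corollary~\ref{c:O}. The restriction $\Ext(Z_0)\to H^1(C,G\otimes A^{-1})$ is surjective, as in Lemma~\ref{l:stable}. By Proposition~\ref{p:span} these sections span $\cW(C)$.
\end{proof}

Let $R$ be an Artinian quotient of the local ring of $P$ at $C$. The rest of this section proves the following.

\begin{prop}\label{p:length}
$\operatorname{length}(\cV\otimes R)\le\operatorname{length}(\cW\otimes R)$.
\end{prop}

Put $\sV=\cV\otimes R$, and let $\sigma\in H^0(L)\otimes R$ be an equation of $\cC_R$. It trivializes $\cO_P(1)$ over $R$. So the maps $V_n^\vee\to H^0(\cV(n))$ give elements
\[
u_n\in V_n\otimes\sV\quad(n\ge n_0),\qquad\partial u_{n+1}=\sigma u_n.
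\]
By Proposition~\ref{p:fg}, the coefficients of $u_{n_0}$ generate $\sV$ over $R$.

Where $H^0(W(H)\otimes I_Z)=0$, the spaces $\Ext(Z)$ form a vector bundle on the Hilbert scheme. We pull $u_n$ back to its total space, using Lemma~\ref{l:stable} to extend across the non-stable locus. Since $\lambda(E)=\lambda(G)\otimes\lambda(A)\otimes\Nm_Z(L)$, we get
\[
u(Z,\epsilon)\in\Nm_Z(L)\otimes\sV.
\]
This is homogeneous of degree $d$ in $\epsilon$. Indeed, scaling $G$ by $t$ and $A$ by $t^{1-r}$ multiplies $\epsilon$ by $t^r$. It acts on $\lambda(G)\otimes\lambda(A)$ with weight $(r-1)\chi(A|_C)-\chi(G|_C)=rd$.

If $Z\subset Z'$ has colength one, with residual point $x$, then $\Ext(Z)\subset\Ext(Z')$, and \eqref{e:partial} gives
\begin{equation}\label{e:hecke}
u(Z',\epsilon)=\sigma(x)\,u(Z,\epsilon)\qquad(\epsilon\in\Ext(Z)).
\end{equation}
The nested Hilbert scheme is smooth, so this identity holds in families.

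Choose a linear section of the surjection $H^0(W|_{Z_0})^\vee\to H^0(W)^\vee$. For $Z$ disjoint from $Z_0$, it lets us correct each $\eta\in H^0(W|_Z)^\vee$ by a functional on $Z_0$, to get $\tilde\eta\in\Ext(Z_0\sqcup Z)$. For $Z$ of length $d$ put
\[
q(Z,\eta)=u(Z_0\sqcup Z,\tilde\eta)/\Nm_{Z_0}(\sigma).
\]
This is a section of $\Sym^dW^{[d]}\otimes L_{(d)}\otimes\sV$ on $(X\setminus Z_0)^{[d]}$. Let $\bar q$ be its restriction to $\cC_R^{[d]}$, where the tensor product with $\sV$ is taken over $R$.

\begin{lem}\label{l:norm}
On the Gorenstein locus of $X^{[d]}$, the bundle $\cQ_d(W)\otimes\det L^{[d]}$ is a subbundle of $\Sym^dW^{[d]}\otimes L_{(d)}$. There is a section of $\cQ_d(W)\otimes\det L^{[d]}\otimes_R\sV$ on $\cC_R^{[d]}$ which equals $\bar q$ on that locus.
\end{lem}

\begin{proof}
On the Gorenstein locus $\omega_Z$ is invertible, and the dual of $W^{[d]}$ is $H^0(W^\vee\otimes\omega_Z)$. Also $\Nm(\omega_Z)=(\det\cO^{[d]})^{-2}$. Since $\tau_*\cO$ is a quotient of $(\cO^{[d]})^{\otimes d}$, we get a surjection
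\[
(\Sym^dW^{[d]})^\vee\longrightarrow\bigl(\tau_*\rho^*(W^\vee)^{\boxtimes d}\bigr)^{\fS_d}\otimes(\det\cO^{[d]})^{-2}.
\]
By the pairing in Theorem~\ref{t:haiman}, the dual of the target is $\cQ_d(W)\otimes\det\cO^{[d]}$. This proves the first statement. Over the curvilinear locus, and after any base change, the subbundle consists of the forms $q$ with
\begin{equation}\label{e:norm}
q(w\eta)=\Nm(w)\,q(\eta)\qquad(w\in\cO_Z).
\end{equation}

The sheaf $\cO_{\cC_R^{[d]}}\otimes_R\sV$ is Cohen--Macaulay. By Lemma~\ref{l:hilb}, the curvilinear locus is dense and the non-Gorenstein locus has codimension at least $2$. So it suffices to prove \eqref{e:norm} for $\bar q$ on the curvilinear locus.

There we can locally write $\cO_Z=\cO[y]/(\psi(y))$, with $\psi$ monic of degree $d$. Over $\cO'=\cO[t]/(\psi(t))$, the polynomial $\psi(y)/(y-t)$ defines a subscheme of $Z$ of colength one. Its residual point lies on $\cC_R$. If $w(t)=0$, then $w\eta$ factors through this subscheme, so $\bar q(w\eta)=0$ by \eqref{e:hecke}. Thus the form $w\mapsto\bar q(w\eta)$ is killed by the restriction map
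\[
\Sym^d(\cO_Z^\vee)/\cO\cdot\Nm\longrightarrow\Sym^d_{\cO'}\bigl(\{w:w(t)=0\}^\vee\bigr).
\]

We claim that this map of vector bundles is injective on every fibre. Let $\C[y]/(y^k)$ be a local factor of $\cO_Z$, and write $w=w_0+w_1y+\cdots$ on it. A form in the kernel vanishes modulo $t^k$ under the substitution $w_0=-tw_1-t^2w_2-\cdots$. Looking at the lowest power of $t$ shows that it is divisible by $w_0^k$. The product of these powers over all local factors is $\Nm(w)$, which has degree $d$. This proves the claim.

So the map is locally split, and $\bar q(w\eta)$ is a multiple of $\Nm(w)$. Setting $w=1$ gives \eqref{e:norm}.
\end{proof}

\begin{lem}\label{l:polar}
Let $\sV\to\C$ be a map of $R$-modules. If the image of $\bar q$ vanishes on the open set of reduced subschemes in $C^{[d]}$, then the image of $u_{n_0}$ is zero.
\end{lem}

\begin{proof}
We use the same letters for the images, so that $\sigma$ is now an equation of $C$. Let $\mathcal E$ be the union of the spaces $\Ext(Z)$ over all finite sets $Z\supset Z_0$ disjoint from $C$. By \eqref{e:hecke},
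\[
p(\epsilon)=u(Z,\epsilon)/\Nm_Z(\sigma)
\]
is a well-defined form of degree $d$ on $\mathcal E$. Let $b$ be its polarization.

For distinct points $z_1,\dots,z_d\notin Z_0$ and $\eta_i\in W(z_i)^\vee$, consider the part of $q(\{z_i\},\sum\eta_i)$ that is linear in each $\eta_i$. It is a section of $(W\otimes L)^{\boxtimes d}$ outside codimension two. So it extends to an element $f\in H^0(W\otimes L)^{\otimes d}$. For distinct $z_i\notin C\cup Z_0$ we have
\begin{equation}\label{e:polar}
d!\,b(\tilde\eta_1,\dots,\tilde\eta_d)=\langle f/\sigma^{\boxtimes d},\ \eta_1\otimes\dots\otimes\eta_d\rangle.
\end{equation}

We claim that \eqref{e:polar} also holds when some of the $z_i$ coincide. Let $(z(t),\eta(t))$ move along a curve outside $C\cup Z_0$, and let $\epsilon\in\Ext(Z)$, where we may assume $z(0)\in Z$. The flat limit of $Z\cup\{z(t)\}$ contains $Z$ with colength one. The classes $\epsilon+\tilde\eta(t)$ converge in the bundle $\Ext$ to $\epsilon+\tilde\eta(0)\in\Ext(Z)$. By \eqref{e:hecke}, $p(\epsilon+\tilde\eta(t))$ is continuous at $t=0$. So both sides of \eqref{e:polar} are continuous when one point moves along a curve. Moving the points one at a time proves the claim.

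By hypothesis $f$ vanishes on the scheme $C^d$ away from the diagonals. As $C^d$ is Cohen--Macaulay, $f$ vanishes on all of it. So $f$ is a sum of tensors with one factor in $\sigma H^0(W)$. Let $\epsilon=\sum_z\epsilon_z\in\mathcal E$ have support disjoint from $Z_0$. Since $\epsilon$ kills $H^0(W)$, we have $\epsilon=\sum_z\tilde\epsilon_z$, and
\[
d!\,p(\epsilon)=\langle f/\sigma^{\boxtimes d},\epsilon^{\otimes d}\rangle=0.
\]

For a general bundle $E\in\fM_{n_0}$, a general map $G\to E$ has cokernel $A\otimes I_Z$, with $Z$ reduced and disjoint from $C\cup Z_0$. By \eqref{e:partial}, $u_{n_0}(E)$ is a multiple of $p(\epsilon)$, where $\epsilon$ is the class of this extension. So $u_{n_0}=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:length}]
By \eqref{e:dual}, the section in Lemma~\ref{l:norm} is an $R$-linear map $\cW\otimes R\to\sV$. If it were not surjective, some nonzero map $\sV\to\C$ would kill it. By Lemma~\ref{l:polar} that map would kill $u_{n_0}$, whose coefficients generate $\sV$. This is a contradiction.
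\end{proof}

\section{The strange duality isomorphism}

We can now assemble the results of the preceding sections.

\begin{thm}\label{t:main}
Let $X$ be a smooth complex projective surface, $H$ an ample divisor, and $L$ the line bundle of a smooth irreducible curve with $L^2>0$. Let $r\ge2$, and let $\xi$ be a line bundle with $r\mid\xi\cdot L$. For all sufficiently large $n$:
\par(i) the map $\mathrm{SD}_n\colon H^0(M_n,\lambda)^\vee\to H^0(\bJ,\Theta(n))$ is an isomorphism;
\par(ii) $H^q(\bJ,\Theta(n))=0$ for $q>0$.
\end{thm}

\begin{proof}
By Propositions~\ref{p:onto} and~\ref{p:length}, the map $\cV\to\cW$ is an isomorphism modulo every power of every maximal ideal of $P$. So it is an isomorphism. By Proposition~\ref{p:fg}, $V_n^\vee=H^0(P,\cV(n))$ for $n\gg0$. By Theorem~\ref{t:W} and Serre vanishing, applied to the finitely many direct images that can contribute,
\[
H^q(\bJ,\Theta(n))=H^0(P,R^q\pi_*\Theta(n))\qquad(q\ge0,\ n\gg0).
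\]
This is $H^0(P,\cW(n))$ for $q=0$, and zero for $q>0$.
\end{proof}

The bundle $\Theta$ descends to the projective moduli space $J$, because $\delta$ vanishes on the stable factors of a semistable sheaf. Restricting $\mathrm{SD}_n$ to the classical truncation gives Le Potier's map
\begin{equation}\label{e:classical}
H^0(M_n,\lambda)^\vee\longrightarrow H^0(J,\Theta(n)).
\end{equation}

\begin{cor}\label{c:classical}
Keep the hypotheses of Theorem~\ref{t:main}.
\par(i) If $-K$ is nef, or if every curve in $|L|$ is reduced, then \eqref{e:classical} is an isomorphism for $n\gg0$.
\par(ii) In general the kernel and cokernel of \eqref{e:classical} have dimension $O(n^k)$, where $k$ is the dimension of the locus of non-reduced curves in $|L|$.
\end{cor}

\begin{proof}
For $B$ sufficiently ample, the map $\fP^\circ_{B^{-1}}\to\fF$ is smooth over $\fF^{ss}$. Its image contains every semistable sheaf with reduced support. By Lemma~\ref{l:PT}, $\fF^{ss}\to\bD_L$ is therefore flat over reduced curves, and $\bJ$ is classical there. So the map from $\cW$ to the direct image of $\Theta$ from $J$ is an isomorphism over reduced curves. This gives (ii) and the second case of (i).

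Suppose that $-K$ is nef. Then $H^1(L)=H^2(L)=0$ by Kawamata--Viehweg vanishing. So the fibre of $\bD_L$ over the point $L$ of the derived Picard stack is $H^0(L)\setminus0$. Hence the fibre of $\fF^{ss}$ over $L$ is a $\mathbb G_m$-torsor over $\bJ$. Its tangent complex is
\[
\fib\bigl(\operatorname{tr}\colon\RHom(F,F)\to\RG(\cO_X)\bigr)[1].
\]
The trace is surjective on $\Ext^2$, because either $p_g=0$ or $K$ is trivial. So $\bJ$ is quasi-smooth, of virtual dimension $L^2+\chi(\cO_X)-1=\dim P+g-1$. Yuan \cite[Theorem 1.2]{Y3} shows that the stack of pure sheaves with support $C$ has dimension at most $g-1$ if $K$ has degree $\le0$ on every component of $C$. So $\bJ$ has its virtual dimension, and is classical.
\end{proof}

\begin{cor}\label{c:formula}
Fix $a\gg0$ in \eqref{e:AG}, and put $l=\dim|L|$. For $n\gg0$,
\[
H^0(M_n,\lambda)^\vee\cong H^0\bigl(|L|,\ R^dh_*\cQ_d(G^\vee\otimes A)^\vee\otimes\cO(n-c_2(A\oplus G))\bigr).
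\]
In particular $h^0(M_n,\lambda)$ is eventually a polynomial in $n$. This polynomial does not depend on $H$, and its leading term is $r^gn^l/l!$.
\end{cor}

\begin{proof}
Combine Theorems~\ref{t:main} and~\ref{t:W}. The definition of $\cW$ does not involve $H$. Its fibre at a general curve is the space of theta functions of order $r$ on the Jacobian, which has dimension $r^g$.
\end{proof}

\end{document}
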